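\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sign}{sign}

\begin{document}

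\title{Crossed fusion categories and their Gauss sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every crossed fusion category a family of numbers, indexed by marked Kirby diagrams, and prove that it determines the category up to equivalence. In the pointed case these numbers separate the orbits in Naidu's classification, and a subfamily decides when two quasi-abelian $3$-cocycles give the same braided group-theoretical category. We also prove that a modular category is determined by its colored link invariants. Up to an explicit sign twist, which is absent for unitary categories, it is determined by its invariants of closed $3$-manifolds, and also by its projective representations of mapping class groups. No bound on the number of components, or on the genus, suffices for all categories.
\end{abstract}

\maketitle

\section{Introduction}

Crossed categories, or braided group-crossed categories, originate in Turaev's work on homotopy field theory \cite{Tu2}. Such a category $\C$ is graded by a finite group $G$, carries a compatible action of $G$, and has a braiding twisted by this action. Its equivariantization $\C^G$ is an ordinary braided category. Naidu \cite[Theorem~4.4]{N} classified the crossed fusion categories that are pointed. They are the categories $\C(\xi)$ attached to quasi-abelian $3$-cocycles $\xi$ on finite crossed modules $\X=(G,X,\partial)$, and their equivalence classes are the orbits of $\Aut(\X)$ on $H^3_{qa}(\X,\K^\times)$. Using \cite{NNW}, he deduced that every braided group-theoretical category has the form $\C(\xi)^G$. A related cohomological classification was recently given in \cite{GRW}.

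This leaves three problems. First, for trivial $G$ a cohomology class is a quadratic form, to which the classical method of Gauss sums applies (cf.\ \cite{KK,DG}), but for general $G$ the classification supplies no numerical invariants. Second, cocycles on non-isomorphic crossed modules can have equivalent equivariantizations, so braided group-theoretical categories are listed with undetermined repetitions. Third, only pointed categories are covered. Our main result, Theorem~\ref{main}, addresses all three. We define \emph{Gauss sums} of an arbitrary crossed fusion category, one for each marked Kirby diagram, and prove that two crossed fusion categories are equivalent if and only if their Gauss sums agree. An explicit subfamily agrees if and only if the equivariantizations are equivalent. For $\C(\xi)$ the sums are computed directly from $\xi$.

For modular categories, the search for complete invariants has a history of its own. Mignard and Schauenburg \cite{MS} showed that modular data are not enough. Further link invariants were proposed in \cite{BDG}, and Luo and Tian \cite{LT} recently showed that even all links with at most two components are not enough. Wen \cite{W} proposed that the representations of mapping class groups should characterize the theory, and \cite{WW} confirms that genus two separates the smallest examples of \cite{MS}. We prove that the colored framed links in $S^3$ determine any modular category. Closed $3$-manifolds determine it exactly up to a sign twist by a $\mathbb Z/2$-grading (Theorem~\ref{links}), and the projective representations of mapping class groups determine it up to the same twist (Theorem~\ref{mcg}). When dimensions are positive there is no twist, so Wen's proposal holds for unitary modular categories.

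These results cannot be truncated. For every $k$ we construct two inequivalent twisted doubles whose invariants agree, under one bijection of simple objects, on all links carrying at most $k$ different colors (Theorem~\ref{sharp}). This extends the negative answer of \cite{LT} from two components to any number.

The closest earlier work on the positive side is that of Hagge and Titsworth \cite{HT}. Using geometric invariant theory and Ocneanu rigidity, they showed that invariant polynomials in the associator separate the fusion categories with given fusion rules. Similar results for Hopf algebras are in \cite{DKS,Me}. We follow this approach, and add that the generating invariants are evaluations of Kirby diagrams and that the labels can be recovered from unlabelled sums. The sums themselves are essentially the dichromatic invariants studied in \cite{BB}.

Section~2 collects the known results that we use. Section~3 shows that Kirby diagrams determine a premodular category. Section~4 contains the classification of crossed fusion categories, and Section~5 treats modular categories. The examples are constructed in Section~6.

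\section{Preliminaries}

\subsection{Conventions}
We work over an algebraically closed field $\K$ of characteristic $0$, and fix an embedding into $\K$ of the field of complex algebraic numbers. Our references for tensor categories are \cite{EGNO,ENO,BK}. We use Ocneanu rigidity in the following form: there are finitely many isomorphism classes of tensor functors between two given fusion categories \cite[Theorem~2.31]{ENO}.

\subsection{Premodular categories}
Let $\B$ be a premodular category, that is, a ribbon fusion category. We write $I=I(\B)$ for its set of classes of simple objects, and $d(a)$, $\theta_a$ for the dimension and twist of $a\in I$. Each $d(a)$ is a nonzero real algebraic number \cite[Theorem~2.3]{ENO}. Primes will denote the corresponding data of a second category $\B'$. For $Y\in\B$, let $P_Y$ be the projection of $Y$ onto its isotypic component of type $\one$.

A \emph{sign} on $\B$ is a map $\epsilon:I\to\{\pm1\}$ such that $\epsilon(c)=\epsilon(a)\epsilon(b)$ whenever $c$ occurs in $a\ot b$. Give the symmetric category $\mathrm{sVec}$ of super vector spaces the trivial twist, so that the odd line has dimension $-1$. The \emph{sign twist} $\B^\epsilon$ is the subcategory of $\B\boxtimes\mathrm{sVec}$ whose simple objects are the $a\boxtimes\K_{\epsilon(a)}$, where $\K_1$ and $\K_{-1}$ are the even and odd lines. It has the same fusion rules and twists as $\B$, and its dimensions are $\epsilon(a)d(a)$.

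\subsection{Crossed categories}
Crossed fusion categories and their equivalences are as in \cite[Section~2]{N}. In particular, the grading need not be faithful, and an equivalence includes an isomorphism of the groups. The category $\C^G$ contains $\Rep G$ as a braided subcategory.

\begin{lemma}\label{pairs}
Crossed fusion categories $\C,\C'$ with groups $G,G'$ are equivalent if and only if some braided equivalence $\C^G\to\C'^{G'}$ carries $\Rep G$ onto $\Rep G'$.
\end{lemma}
\begin{proof}
Equivariantization is an equivalence from the $2$-category of $G$-crossed fusion categories to that of braided fusion categories containing $\Rep G$ \cite[Theorem~4.44]{DGNO}. By uniqueness of symmetric fiber functors \cite[Theorem~3.2]{DM}, every braided equivalence $\Rep G\to\Rep G'$ is isomorphic to one induced by a group isomorphism. These two facts give the claim.
\end{proof}

\subsection{Invariant theory}\label{git}
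Let $\Gamma=\prod_t GL(H_t)$, with finitely many finite-dimensional spaces $H_t$. Let $\Gamma$ act on a finite direct sum of tensor products of the $H_t$ and $H_t^*$. A point is then a list of tensors. A \emph{complete contraction} is the function obtained by multiplying some of these tensors, with repetitions allowed, and pairing every factor $H_t$ with a factor $H_t^*$. The complete contractions span the invariant polynomials \cite[Section~5.3]{GW}, and invariant polynomials separate distinct closed orbits \cite[Corollary~1.2]{MFK}.

\subsection{Reshetikhin--Turaev theory}
Let $\B$ be modular, and choose $\dd$ with $\dd^2=\dim\B$. Put $\Delta_\pm=\sum_a\theta_a^{\pm1}d(a)^2$ and $\kappa=\Delta_+/\dd=\dd/\Delta_-$. The $\theta_a$ and $\kappa$ are roots of unity \cite[Theorem~3.1.19]{BK}. Let $\Omega=\sum_a d(a)a$. All closed $3$-manifolds are connected and oriented. Suppose $M$ is obtained by surgery on a framed link $L$ with $m$ components, and $T$ is a colored link in the complement of $L$. Then
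\begin{equation}\label{RT}
\tau(M,T)=\kappa^{-\sign L}\,\dd^{-m-1}\{L\cup T\},
\end{equation}
where $\sign L$ is the signature of the linking matrix, and braces denote evaluation with $L$ colored by $\Omega$. Thus $\tau(S^3)=\dd^{-1}$ and $\tau(S^1\times S^2)=1$. We need the following standard facts \cite[Chapters~II, IV]{Tu1}, \cite{BK,MR}.

(T1) A $0$-framed circle colored by $\Omega$ around a strand colored by $Y$ acts as $\dd^2P_Y$.

(T2) The mapping class group of the closed surface $\Sigma_g$ has a projective representation $\rho_g$. A colored link $T\subset\Sigma_g\times[0,1]$ defines an operator $O(T)$ on the same space, and stacking corresponds to composition. We have
\[
\rho_g(f)O(T)\rho_g(f)^{-1}=O(f(T)),\qquad \tr O(T)=\tau(\Sigma_g\times S^1,T).
\]
If $\Sigma_g\times[0,1]$ is embedded in $M$, then $\tau(M,T)$ depends on $T$ only through $O(T)$.

(T3) Give a simple closed curve $\gamma\subset\Sigma_g$ the color $\Omega$ and framing $-1$ relative to the surface. Then $\hat t_\gamma=\Delta_-^{-1}O(\gamma)$ represents the Dehn twist along $\gamma$. In a handlebody where $\gamma$ bounds a disc, it acts by the full twist on the strands crossing that disc. In particular, it is diagonalizable with eigenvalues among the $\theta_a$. The $\hat t_\gamma$ satisfy the lantern relation exactly, since it is an identity between full twists of three ribbons.

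\section{Gauss sums of premodular categories}

\subsection{Kirby diagrams}
A \emph{Kirby diagram} $D$ is an oriented framed link in $S^3$ together with finitely many disjoint embedded discs, whose interiors meet the link transversally and whose boundaries miss it. These boundaries are the dotted circles of Kirby calculus. We write $\pi_0(D)$ for the set of components of the link.

Draw $D$ so that each disc is a horizontal segment crossed by parallel strands. Given a coloring $\lambda:\pi_0(D)\to I$, insert $P_Y$ at each disc, where $Y$ is the tensor product of the colors crossing it, dualized according to orientation. Denote the value of the resulting ribbon graph by $\ev{D;\lambda}$. It does not depend on the drawing, because $P$ is natural and compatible with duals.

Let $E_r$ be the closure of the trivial braid on $r$ strands, with one disc crossing all strands. Then
\begin{equation}\label{Er}
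\ev{E_r;a_1,\dots,a_r}=\dim\Hom(\one,a_1\ot\dots\ot a_r).
\end{equation}
If $\phi_i:\one\to Y$ and $\psi_i:Y\to\one$ are bases with $\psi_i\phi_j=t\delta_{ij}$, $t\ne0$, then
\begin{equation}\label{cut}
\textstyle\sum_i\phi_i\psi_i=tP_Y.
\end{equation}
In $\mathrm{sVec}$ a link evaluates to the product of the dimensions of its colors. Also $P_Y=0$ when $Y$ is odd for a sign $\epsilon$. Hence
\begin{equation}\label{twist}
\ev{D;\lambda}_{\B^\epsilon}=\ev{D;\lambda}_{\B}\prod_{K\in\pi_0(D)}\epsilon(\lambda(K)).
\end{equation}

\begin{definition}
Let $J=(J_1,\dots,J_s)$ be a list of subsets of $I$. A \emph{marking} of $D$ is a list $S=(S_1,\dots,S_s)$ of subsets of $\pi_0(D)$. A coloring \emph{obeys} $S$ if $\lambda(S_j)\subseteq J_j$ for all $j$. The \emph{Gauss sum} of $(D,S)$ is
\[
Z_{\B,J}(D,S)=\sum_{\lambda\text{ obeying }S}\ev{D;\lambda}\prod_{K\in\pi_0(D)}d(\lambda(K)).
\]
For $s=0$ we write $Z_\B(D)$.
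\end{definition}

\subsection{Colored diagrams}
Put $H_{ab}^c=\Hom(c,a\ot b)$ for $a,b,c\in I$, and identify its dual with $\Hom(a\ot b,c)$ by composition. The associator and the braiding have blocks
\[
F^{abc}_{l;ij}:H_{ab}^i\ot H_{ic}^l\to H_{bc}^j\ot H_{aj}^l,\qquad R_{ab}^c:H_{ab}^c\to H_{ba}^c.
\]
Their inverses have blocks $\bar F$, $\bar R$ in the opposite directions. Let $\mathcal T$ be the vector space of all lists $(F,\bar F,R,\bar R)$ of linear maps of these shapes, and let $x\in\mathcal T$ be the point given by $\B$. The group $\Gamma=\prod GL(H_{ab}^c)$ acts on $\mathcal T$.

Consider the points at which $\bar F,\bar R$ are inverse to $F,R$ and the pentagon and hexagon equations hold. They form a closed $\Gamma$-stable subset. They are precisely the braided monoidal structures on the category $\B$ with its given tensor product functor. (As in \cite[Definition~2.1.1]{EGNO}, unit constraints need not be included in the data.) An element of $\Gamma$ taking one such point to another is a structure of braided tensor equivalence on the identity functor.

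\begin{lemma}\label{contraction}
For each complete contraction on $\mathcal T$ there are a Kirby diagram $D$, a coloring $\lambda$ and integers $n_a$ such that the value of the contraction at $x$ is $\ev{D;\lambda}\prod_a d(a)^{n_a}$. These data depend only on the pattern of the contraction, and not on $\B$.
\end{lemma}
\begin{proof}
A matrix entry of a block of $F$, $\bar F$, $R$ or $\bar R$ is a scalar endomorphism of a simple object $l$. So it is $d(l)^{-1}$ times the value of a closed ribbon graph, with one trivalent coupon for each tensor factor. Up to such dimension factors, a complete contraction is therefore computed by a split union of graphs whose coupons are grouped in pairs. In each pair, the coupons are labelled by $\phi_i:c\to a\ot b$ and $\psi_i:a\ot b\to c$, and we sum over dual bases.

Bend the strand $c$ at both coupons. This gives bases $\tilde\phi_i:\one\to Y$ and $\tilde\psi_i:Y\to\one$, where $Y=a\ot b\ot c^*$, with $\tilde\psi_i\tilde\phi_j=d(c)\delta_{ij}$. By an isotopy of the whole graph, move the coupon $\tilde\psi_i$ directly beneath $\tilde\phi_i$. By \eqref{cut}, the sum over $i$ replaces the two coupons by $d(c)$ times three strands crossing a disc. Colors and orientations match along these strands. After doing this for every pair, we are left with a colored Kirby diagram.
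\end{proof}

The next lemma is a braided form of the rigidity argument in \cite{HT}.

\begin{lemma}\label{closed}
The orbit $\Gamma x$ is closed.
\end{lemma}
\begin{proof}
A point $y\in\overline{\Gamma x}$ defines a semisimple braided monoidal category $\B_y$. We first show that it is rigid. For $a\in I$, the blocks $F^{aa^*a}_{a;\one\one}$ and $\bar F^{aa^*a}_{a;\one\one}$ lie in mutually dual one-dimensional spaces. Their product is $\Gamma$-invariant. It is nonzero at $x$ by rigidity of $\B$, so it is nonzero at $y$. Hence in $\B_y$ we can choose $\mathrm{coev}:\one\to a\ot a^*$ and $\mathrm{ev}:a^*\ot a\to\one$ for which the zigzag composite on $a$ is the identity. The zigzag composite $z$ on $a^*$ is a scalar and satisfies $\mathrm{ev}\circ(z\ot\id_a)=\mathrm{ev}$, so $z=1$. As $a\mapsto a^*$ is a bijection, every simple object has both duals. Thus $\B_y$ is a fusion category.

Let $\Theta\subseteq\Gamma$ consist of the elements acting on each $H_{ab}^c$ by $u_au_bu_c^{-1}$, for some $u\in(\K^\times)^I$. It acts trivially on $\mathcal T$. The elements of the stabilizer of $y$ are tensor structures on the identity functor of $\B_y$. If two of them give isomorphic tensor functors, they differ by an element of $\Theta$. By Ocneanu rigidity, the stabilizer is a finite union of cosets of $\Theta$.

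So all orbits in $\overline{\Gamma x}$ have dimension $\dim\Gamma-\dim\Theta$. An orbit in $\overline{\Gamma x}\setminus\Gamma x$ would have smaller dimension than $\Gamma x$, so there is none.
\end{proof}

\begin{theorem}\label{colored}
Let $\B,\B'$ be premodular categories. A bijection $\sigma:I\to I'$ is induced by a ribbon equivalence if and only if $\ev{D;\lambda}=\ev{D;\sigma\lambda}'$ for all colored Kirby diagrams.
\end{theorem}
\begin{proof}
Necessity is clear. Conversely, the unknots with framings $0$ and $1$ show that $\sigma$ preserves dimensions and twists. By \eqref{Er} with $r\le3$, it preserves the unit, duals and fusion rules. Choose linear identifications of the spaces $H_{ab}^c$ of the two categories, so that $\B'$ gives a point $x'\in\mathcal T$. By Lemma~\ref{contraction}, all complete contractions agree at $x$ and $x'$. By Lemma~\ref{closed} and Subsection~\ref{git}, $x'\in\Gamma x$. This gives a braided equivalence inducing $\sigma$. It preserves twists, so it is a ribbon equivalence.
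\end{proof}

\subsection{Uncolored diagrams}
Put
\[
f(D;\lambda)=\ev{D;\lambda}\prod_{K\in\pi_0(D)}d(\lambda(K))^{-1}.
\]
This is multiplicative under split union, and equals $1$ on a $0$-framed unknot.

We can also \emph{merge} two components $K_1\ne K_2$. By an isotopy, put a local maximum of $K_1$ directly beneath a local minimum of $K_2$, oriented so that these arcs can be reconnected into two antiparallel vertical strands. Reconnect them, and place a new disc across the two strands. If the merged component has color $a$, then \eqref{cut} shows that the new diagram evaluates to $d(a)^{-1}$ times the old one, with $K_1$ and $K_2$ both colored $a$. Thus merging restricts the function $f(D;-)$ to the colorings with $\lambda(K_1)=\lambda(K_2)$. We let the merged component inherit the marks of both.

The following argument is modelled on Lov\'asz's treatment of weighted graphs \cite{Lo}.

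\begin{lemma}\label{relabel}
Suppose $Z_{\B,J}=Z_{\B',J'}$ on all marked diagrams. Then there is a bijection $\sigma:I\to I'$ with $\sigma(J_j)=J_j'$ for all $j$, $d'(\sigma a)^2=d(a)^2$ for all $a$, and $f'(D;\sigma\lambda)=f(D;\lambda)$ for all $D,\lambda$.
\end{lemma}
\begin{proof}
We may assume $k=|I|\ge|I'|$. A marked diagram $(D,S)$ and a map $\ell:\pi_0(D)\to\{1,\dots,k\}$ define a function $h$ on $I^k\sqcup I'^k$. Its value at $u$ is $f(D;u\circ\ell)$ if $u\circ\ell$ obeys $S$, and $0$ otherwise; on $I'^k$ we use $f'$ and $J'$. Using split unions, we see that these functions span a unital algebra $\mathcal A$. Hence $\mathcal A$ is the algebra of all functions that are constant on the blocks of some partition of $I^k\sqcup I'^k$.

Put $w(u)=\prod_i d(u_i)^2$. By adding split unknots and merging components with equal labels, we can make $\ell$ bijective without changing $h$. The sums of $hw$ over $I^k$ and over $I'^k$ are then the two Gauss sums of one marked diagram. Therefore
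\begin{equation}\label{integral}
\sum_{u\in I^k}h(u)w(u)=\sum_{u\in I'^k}h(u)w(u),\qquad h\in\mathcal A.
\end{equation}

The diagram $E_2$ with one orientation reversed shows that $\mathcal A$ contains the functions $\delta_{u_i,u_j}d(u_i)^{-2}$, including those with $i=j$. Thus $w$ is a nonzero constant on each block. By \eqref{integral}, each block has equally many points in $I^k$ and in $I'^k$.

Let $u\in I^k$ enumerate $I$, and choose $u'\in I'^k$ in the same block. The functions just displayed show that the $u_i'$ are distinct and that $d'(u_i')^2=d(u_i)^2$. So $\sigma(u_i)=u_i'$ defines a bijection. Every coloring by $I$ has the form $u\circ\ell$, which gives $f'(D;\sigma\lambda)=f(D;\lambda)$. Marked unknots give $\sigma(J_j)=J_j'$.
\end{proof}

\begin{theorem}\label{uncolored}
We have $Z_{\B,J}=Z_{\B',J'}$ if and only if, for some sign $\epsilon$, there is a ribbon equivalence $\B^\epsilon\to\B'$ carrying each $J_j$ onto $J_j'$.
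\end{theorem}
\begin{proof}
By \eqref{twist}, sign twists do not change Gauss sums. Conversely, take $\sigma$ from Lemma~\ref{relabel}, and put $\epsilon(a)=d'(\sigma a)/d(a)=\pm1$. Then
\[
\ev{D;\sigma\lambda}'=\ev{D;\lambda}\prod_K\epsilon(\lambda(K)).
\]
For $D=E_3$ both evaluations are nonnegative integers. So $\epsilon(a)\epsilon(b)\epsilon(c)=1$ whenever $\one$ occurs in $a\ot b\ot c$. Since $\epsilon(c^*)=\epsilon(c)$, the map $\epsilon$ is a sign. By \eqref{twist}, Theorem~\ref{colored} applies to $\B^\epsilon$ and $\B'$.
\end{proof}

\section{Classification of crossed fusion categories}

\subsection{Gauss sums of a crossed category}
Let $\C$ be a crossed fusion category with group $G$, and put $\B=\C^G$.

Suppose first that $\B$ is pseudo-unitary. It then has a canonical spherical structure, with $d=\FPdim$. This case includes all pointed $\C$, since then $\FPdim\B$ is an integer \cite[Propositions~8.23, 8.24]{ENO}. We put
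\[
Z_\C(D,S_1)=Z_{\B,J}(D,S_1),\qquad J=(J_1),\quad J_1=I(\Rep G).
\]

In general we use the sphericalization $\widetilde\B$; see \cite[Remark~3.1, Proposition~5.14]{ENO} and \cite[Section~7.21]{EGNO}. This is the equivariantization of $\B$ under the canonical action of $\mathbb Z/2$ by the double dual functor. It has a canonical spherical structure. It is braided, because the double dual functor is braided. Define three subsets of $I(\widetilde\B)$:
\begin{itemize}
\item $J_1$ consists of the objects whose image in $\B$ lies in $\Rep G$;
\item $J_2$ consists of the two simple objects of $\Rep(\mathbb Z/2)\subseteq\widetilde\B$;
\item $J_3$ consists of the objects of positive dimension.
\end{itemize}
We put $\widetilde Z_\C=Z_{\widetilde\B,(J_1,J_2,J_3)}$.

\subsection{Classification}

\begin{theorem}\label{main}
Let $\C,\C'$ be crossed fusion categories with groups $G,G'$.
\begin{enumerate}
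\item[(i)] They are equivalent if and only if $\widetilde Z_\C=\widetilde Z_{\C'}$ on all marked Kirby diagrams.
\item[(ii)] The braided categories $\C^G$ and $\C'^{G'}$ are equivalent if and only if $\widetilde Z_\C=\widetilde Z_{\C'}$ on all marked Kirby diagrams with $S_1=\emptyset$.
\item[(iii)] If both equivariantizations are pseudo-unitary, then (i) and (ii) hold with $Z$ in place of $\widetilde Z$. If both are also nondegenerate, then diagrams without discs suffice.
\end{enumerate}
\end{theorem}
\begin{proof}
All the constructions are canonical, so the conditions are necessary.

Assume the condition in (ii), and apply Theorem~\ref{uncolored} with $J_2,J_3$. The resulting bijection $\sigma$ satisfies $d'(\sigma a)=\epsilon(a)d(a)$ and preserves $J_3$, so $\epsilon=1$. We get a braided equivalence $\widetilde\B\to\widetilde{\B'}$ preserving $\Rep(\mathbb Z/2)$. De-equivariantization gives a braided equivalence $\B\to\B'$ compatible with the forgetful functors. This proves (ii).

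Under the condition in (i), we can also require $\sigma(J_1)=J_1'$. The images of the objects in $J_1$ generate $\Rep G$, so the equivalence $\B\to\B'$ carries $\Rep G$ onto $\Rep G'$. Now apply Lemma~\ref{pairs}.

For (iii), apply Theorem~\ref{uncolored} directly to $\B$ and $\B'$. Their dimensions are positive, so again $\epsilon=1$, and Lemma~\ref{pairs} applies. In the nondegenerate case, (T1) replaces each disc by an unmarked $0$-framed component, at the cost of a factor $\dim\B$. This factor is itself the Gauss sum of the unknot.
\end{proof}

For a normalized quasi-abelian $3$-cocycle $\xi$, write $Z_\xi=Z_{\C(\xi)}$. Combining Theorem~\ref{main} with \cite[Theorems~4.4 and 5.3]{N} gives the following.

\begin{corollary}
Let $\xi,\xi'$ be normalized quasi-abelian $3$-cocycles on finite crossed modules $\X,\X'$. Some isomorphism $\X\to\X'$ identifies their cohomology classes if and only if $Z_\xi=Z_{\xi'}$. Every braided group-theoretical category is some $\C(\xi)^G$, and $\xi,\xi'$ give equivalent ones if and only if $Z_\xi(D,\emptyset)=Z_{\xi'}(D,\emptyset)$ for all $D$.
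\end{corollary}

\begin{remark}
One can compute $Z_\xi$ without finding the simple objects. By \cite[Section~6]{N}, $\C(\xi)^G$ is the category of modules over an explicit quasi-Hopf algebra $H(\xi)$ with basis $t_xg$. Color the unmarked components by the regular module $H(\xi)$, and the marked ones by $\K G$ placed in degree $e$. At each disc, act by $|G|^{-1}\sum_g t_eg$. The resulting evaluation is $Z_\xi(D,S_1)$. For $G$ trivial, $\xi=(\omega,1,1,c)$, and an unmarked link with linking matrix $(l_{ij})_{i,j\le m}$, it is the classical Gauss sum
\[
\sum_{x\in X^m}\ \prod_{i,j}c(x_i,x_j)^{l_{ij}}.
\]
We do not characterize which functions on diagrams arise from non-pointed categories.
\end{remark}

\section{Modular categories}

Throughout this section, $\B$ and $\B'$ are modular categories, with no unitarity assumption. We fix a positive integer $N$ such that the $N$th powers of $\kappa$, $\kappa'$ and all twists of both categories are $1$. Any multiple of $N$ has the same property.

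\subsection{Links and closed $3$-manifolds}

\begin{theorem}\label{links}
\textup{(i)} A bijection $I\to I'$ is induced by a ribbon equivalence if and only if it preserves the invariants of all colored framed oriented links in $S^3$.

\textup{(ii)} We have $\tau=\tau'$ on all closed $3$-manifolds, for some choice of $\dd$ and $\dd'$, if and only if $\B'$ is ribbon equivalent to a sign twist of $\B$.
\end{theorem}
\begin{proof}
(i) A bijection preserving link invariants preserves dimensions. By (T1) it then preserves the evaluations of all colored Kirby diagrams. Apply Theorem~\ref{colored}.

(ii) A sign twist preserves $\{L\}$ for every $L$, and in particular $\dim\B$ and $\Delta_\pm$. So it preserves $\tau$.

Conversely, let $\tau=\tau'$. The manifold $S^3$ gives $\dd=\dd'$. The $N$-framed unknot has $\{L\}=\dd^2$ and signature $1$, so its surgery has invariant $\kappa^{-1}$. Hence $\kappa=\kappa'$. By \eqref{RT}, $\{L\}=\{L\}'$ for all $L$. By (T1), $Z_\B=Z_{\B'}$, and Theorem~\ref{uncolored} applies.
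\end{proof}

\begin{remark}
If both categories have positive dimensions, the sign is trivial. In general it matters. The semion category has a simple object with self-braiding $\sqrt{-1}$. In its nontrivial sign twist this becomes $-\sqrt{-1}$, so the two are not even braided equivalent.
\end{remark}

\subsection{Mapping class groups}
We first reduce closed manifolds to surface bundles. The idea of exploiting the finite order of the twist comes from the congruence arguments of \cite{La,Gi}.

\begin{lemma}\label{bundle}
For every closed $3$-manifold $M$ there are surface bundles $M^\sharp$ over $S^1$, with connected fibers of arbitrarily large genus, such that $\tau(M^\sharp)=\dd\,\tau(M)$ and $\tau'(M^\sharp)=\dd'\tau'(M)$.
\end{lemma}
\begin{proof}
The manifold $M$ contains a fibered knot $K$ \cite{My}. By summing with trefoils, we can make its genus as large as we like. On the boundary torus of a neighborhood of $K$, let $\mu$ be the meridian and $\nu$ the longitude given by the fiber. Let $K_N$ be the curve in the class $N\nu+\mu$. This cable is fibered, and its genus is $N$ times that of $K$; see, e.g., \cite{BEV}. Surgery on $K_N$ with the framing given by its fiber yields a surface bundle $M^\sharp$.

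This framing differs from the torus framing by $N$, which does not affect evaluations. The curve $K_N$ is the image of $\mu$ under the $\pm N$th power of the Dehn twist along $\nu$, and $\hat t_\nu^N=\id$ by (T3). By (T2), $K_N$ and $\mu$ define the same operator when colored by any $a\in I$. Since $\mu$ is a $0$-framed unknot in $M$,
\[
\tau(M,K_N\text{ colored by }a)=d(a)\tau(M).
\]
The knot $K_N$ is null-homologous and has its Seifert framing. So adding it to a surgery link for $M$ does not change the signature. By \eqref{RT},
\[
\tau(M^\sharp)=\dd^{-1}\sum_a d(a)^2\tau(M)=\dd\,\tau(M).
\]
The same computation applies to $\B'$.
\end{proof}

\begin{theorem}\label{mcg}
Suppose that $\rho_g$ and $\rho_g'$ are isomorphic projective representations for all sufficiently large $g$. Then $\B'$ is ribbon equivalent to a sign twist of $\B$. If both categories have positive dimensions, they are ribbon equivalent.
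\end{theorem}
\begin{proof}
Take $g\ge3$ large and a projective intertwiner $\Psi$. For a nonseparating curve $\gamma$ we have $\Psi\hat t_\gamma\Psi^{-1}=z\hat t'_\gamma$ with $z\in\K^\times$. By (T2), $z$ does not depend on $\gamma$, since all such curves are related by mapping classes. In genus at least $3$ there is a lantern relation in which all seven curves are nonseparating \cite[Section~5.1]{FM}. It gives $z^4=z^3$, so $z=1$. Thus all words in these operators have equal traces for the two categories.

The manifold $\Sigma_g\times S^1$ is surgery on a link $L_0$ with $2g+1$ components and zero linking matrix. Place nonseparating curves $\gamma_1,\dots,\gamma_r$ in successive fibers, framed as in (T3), and let $L$ be their union with $L_0$. Surgery on $L$ gives the mapping torus $M_L$ of the corresponding product of Dehn twists. By (T2), (T3) and \eqref{RT},
\[
\tr(\hat t_{\gamma_1}\cdots\hat t_{\gamma_r})=\Delta_-^{-r}\dd^{-2g-2}\{L\}=\kappa^{r+\sign L}\tau(M_L).
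\]
Consequently, for either choice of $\dd$ and of $\dd'$,
\begin{equation}\label{traces}
\kappa^{r+\sign L}\tau(M_L)=\kappa'^{\,r+\sign L}\tau'(M_L).
\end{equation}

Take $N$ large and even, $g=N-1$, and a standard chain $\gamma_1,\dots,\gamma_{2g}$. These curves form a basis of $H_1(\Sigma_g)$. So the linking matrix of $L$ has a zero diagonal block of size $2g+1$ and an off-diagonal block of rank $2g$. Its size is $4g+1$, and hence $\sign L=0$.

For this chain, $M_L$ is the $0$-surgery on the closure of the two-strand braid $b^{\pm(2N-1)}$, where $b$ is the generator. On $a\ot a$ the braid $b^{2N}$ acts as $\theta_{a\ot a}^N\theta_a^{-2N}=\id$. Hence this $0$-framed torus knot has the same colored invariants as the $0$-framed unknot, and $\tau(M_L)=\tau'(M_L)=1$. Now \eqref{traces} gives $\kappa^{2N-2}=\kappa'^{\,2N-2}$, that is, $\kappa^2=\kappa'^2$. Changing the sign of $\dd'$ if necessary, we may assume $\kappa=\kappa'$.

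Every mapping class of a closed surface is a product of positive twists along nonseparating curves \cite[Section~5.1]{FM}. So \eqref{traces} shows that $\tau=\tau'$ on all surface bundles of large genus. By Lemma~\ref{bundle}, $\dd\,\tau(M)=\dd'\tau'(M)$ for every closed $M$. Taking $M=S^1\times S^2$ gives $\dd=\dd'$. Now apply Theorem~\ref{links}(ii).
\end{proof}

\section{Twisted doubles with the same invariants of bounded size}

As in \cite{LT}, we use a cocycle given by an alternating trilinear form. We pull it back to a nonabelian group, chosen so that the cocycle survives but cannot be detected using few conjugacy classes.

\subsection{Construction}
Fix $k\ge1$ and a prime $p\ge5$. Put $m=2k$, take $n\ge m$, and let $\F$ be the field with $p^n$ elements. Let $\ff_1\oplus\ff_2\oplus\ff_3$ be the free nilpotent Lie algebra of class $3$ over $\F$ on $\ff_1=\F^m$. Put
\[
V=\{(t,t^p,\dots,t^{p^{m-1}})\mid t\in\F\}\subset\ff_1.
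\]
This is an $\F_p$-space of dimension $n$. The Moore determinant gives the following property.
\begin{itemize}
\item[$(*)$] Any set of at most $m$ vectors in $V$ that is independent over $\F_p$ is independent over $\F$.
\end{itemize}
Let $G$ be the $\F_p$-Lie algebra $V\oplus\ff_2\oplus\ff_3$ with the Baker--Campbell--Hausdorff product. It is a $p$-group, in which two elements commute exactly when their bracket vanishes. Write $v_g\in V$ and $w_g\in\ff_2$ for the first two components of $g$. Then
\[
v_{gh}=v_g+v_h,\qquad w_{gh}=w_g+w_h+\tfrac12[v_g,v_h].
\]
We regard an alternating form $\alpha\in\Lambda^3V^*$ as an $\F_p$-valued $3$-cocycle on $G$, by means of $g\mapsto v_g$. Fix a primitive $p$th root of unity $\zeta$.

\begin{lemma}\label{commute}
If $g,h$ commute and $v_g\ne0$, then $(v_h,w_h)=j(v_g,w_g)$ for some $j\in\F_p$.
\end{lemma}
\begin{proof}
In degree two, $[v_g,v_h]=0$. By $(*)$, $v_h=jv_g$ with $j\in\F_p$. In degree three we then get $[v_g,w]=0$, where $w=w_h-jw_g$. In the tensor algebra this reads $v_g\ot w=w\ot v_g$, which forces $w\in\F\,v_g\ot v_g$. Since $w$ is antisymmetric, $w=0$.
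\end{proof}

\begin{lemma}\label{local}
Let $\alpha\in\Lambda^3V^*$, and let $U\subset V$ be a subspace of dimension at most $k$. There are $\alpha_U\in\Lambda^3U^\perp$ and a normalized cochain $\eta:G^2\to\F_p$ such that $\alpha=\alpha_U+d\eta$, and $\eta(g,h)=\eta(h,g)$ whenever $gh=hg$.
\end{lemma}
\begin{proof}
Let $Q\subseteq\Lambda^2V^*$ consist of the forms $\varphi([x,y])$, with $\varphi:\ff_2\to\F_p$ linear over $\F_p$. The annihilator of $Q+\Lambda^2U^\perp$ consists of the elements of $U\wedge V$ killed by the bracket. An element of $U\wedge V$ lies in $\Lambda^2V_0$ for some $V_0\subseteq V$ of dimension at most $2k$. By $(*)$, the bracket is injective on $\Lambda^2V_0$. Therefore $Q+\Lambda^2U^\perp=\Lambda^2V^*$.

Using this twice, we get, modulo $Q\wedge V^*$,
\[
\Lambda^3V^*\equiv\Lambda^2U^\perp\wedge V^*=U^\perp\wedge(U^\perp\wedge V^*)\equiv\Lambda^3U^\perp.
\]
So there are $\alpha_U\in\Lambda^3U^\perp$ and an $\F_p$-bilinear map $\beta:\ff_2\times V\to\F_p$ such that $\alpha-\alpha_U=B_1+B_2+B_3$, where at $(x,y,z)$
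\[
B_1=\beta([x,y],z),\quad B_2=\beta([y,z],x),\quad B_3=\beta([z,x],y).
\]
Define
\[
\eta_1(g,h)=\beta(w_g,v_h),\quad \eta_2(g,h)=\beta(w_h,v_g),\quad \eta_3(g,h)=\beta([v_g,v_h],v_h).
\]
Expanding $d\eta(g,h,l)=\eta(h,l)-\eta(gh,l)+\eta(g,hl)-\eta(g,h)$ for each of these gives
\[
d\eta_1=-\tfrac12B_1,\qquad d\eta_2=\tfrac12B_2,\qquad d\eta_3=B_1-B_3.
\]
Hence $\eta=-4\eta_1+2\eta_2-\eta_3$ satisfies $d\eta=\alpha-\alpha_U$.

Let $g,h$ commute. If $v_g=v_h=0$, then $\eta(g,h)=\eta(h,g)=0$. Otherwise we may assume $v_g\ne0$, and by Lemma~\ref{commute} both values equal $-2j\beta(w_g,v_g)$.
\end{proof}

\begin{lemma}\label{survives}
For $n$ large, there is $\alpha\in\Lambda^3V^*$ such that $\zeta^\alpha$ is nontrivial in $H^3(G,\K^\times)$.
\end{lemma}
\begin{proof}
The map $\Lambda^3V^*\to H^3(V,\K^\times)$ is injective. Indeed, the value of $\zeta^\alpha$ on the cycle obtained by antisymmetrizing $[x|y|z]$ is $\zeta^{6\alpha(x,y,z)}$.

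The kernel $A=\ff_2\oplus\ff_3$ of $G\to V$ is elementary abelian. Its rank $r$ is $n$ times a constant depending only on $m$. By the Lyndon--Hochschild--Serre spectral sequence, the kernel of $H^3(V,\K^\times)\to H^3(G,\K^\times)$ has order at most
\[
|H^1(V,\Hom(A,\K^\times))|\cdot|H^2(A,\K^\times)|\le p^{\,nr+\binom r2}.
\]
Here we used that a $1$-cocycle is determined by its values on $n$ generators. The exponent is quadratic in $n$, while $\dim\Lambda^3V^*=\binom n3$.
\end{proof}

\subsection{Comparison of the doubles}
Choose $n$ and $\alpha$ as in Lemma~\ref{survives}, and put $\omega=\zeta^\alpha$. Consider the Drinfeld centers $\B=\Z(\Vect_G^\omega)$ and $\B'=\Z(\Vect_G)$, with their canonical spherical structures and $\dd=\dd'=|G|$. Both are equivariantizations of crossed pointed categories on the crossed module $(G,G,\id)$ \cite[Section~6]{N}.

\begin{theorem}\label{sharp}
The categories $\B$ and $\B'$ are not braided equivalent. Nevertheless:
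\begin{enumerate}
\item[(i)] There is a bijection $\sigma:I\to I'$, preserving $\Rep G$, such that any $k$ simple objects of $\B$ lie in a fusion subcategory on which $\sigma$ is induced by a ribbon equivalence onto a fusion subcategory of $\B'$. In particular, $\ev{D;\lambda}=\ev{D;\sigma\lambda}'$ whenever $\lambda$ takes at most $k$ values.
\item[(ii)] We have $\tau(M)=\tau'(M)$ whenever $\dim H_1(M,\F_p)\le k$.
\end{enumerate}
\end{theorem}
\begin{proof}
Up to the orientation convention, $\tau$ is the Dijkgraaf--Witten invariant \cite[Chapter~17, Appendix~H]{TV}:
\begin{equation}\label{DW}
\tau(M)=\frac1{|G|}\sum_{\varphi:\pi_1(M)\to G}\langle\varphi^*\omega,[M]\rangle.
\end{equation}
For $\tau'$, every summand is replaced by $1$. We have $H^3(G,\K^\times)=\Hom(H_3(G,\mathbb Z),\K^\times)$, and every class in $H_3(G,\mathbb Z)$ is represented by a closed $3$-manifold. So for some $M$ one of the summands in \eqref{DW} is not $1$. All summands are roots of unity, so $\tau(M)\ne\tau'(M)$. A braided equivalence would preserve the canonical spherical structures, so none exists.

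(i) A simple object $Y$ of $\B$ is supported on the conjugacy class of some $x\in G$. It is classified by the irreducible projective representation of the centralizer of $x$ on $Y_x$, given by the half-braiding. The multiplier of this representation is
\[
\bigl(\omega(g,h,x)\,\omega(x,g,h)/\omega(g,x,h)\bigr)^{\pm1}.
\]
By Lemma~\ref{commute}, the vectors $v_g,v_h,v_x$ are linearly dependent, so the multiplier is identically $1$. The same holds for any other alternating form in place of $\alpha$. Thus the simple objects of $\B$ and $\B'$ are labelled by the same pairs $(x,\pi)$, with $\pi$ an ordinary irreducible representation of the centralizer. Let $\sigma$ match equal labels.

Given $k$ labels $(x_i,\pi_i)$, let $U$ be the span of the $v_{x_i}$, and let $G_U$ be its preimage in $G$. The objects supported on the normal subgroup $G_U$ form a fusion subcategory containing the given objects. Take $\alpha_U$ and $\eta$ from Lemma~\ref{local}, and put $\omega_U=\zeta^{\alpha_U}$.

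The identity functor with tensor structure $\zeta^{\pm\eta}$ is an equivalence $\Vect_G^\omega\to\Vect_G^{\omega_U}$. The induced braided equivalence of centers preserves the underlying graded spaces. It multiplies the half-braiding of $Y_x$ with the simple object of degree $g$ by
\[
\zeta^{\pm(\eta(g,x)-\eta(gxg^{-1},g))}.
\]
This factor is $1$ when $g$ centralizes $x$. So the equivalence preserves labels.

Finally, $\omega_U=1$ whenever one of its arguments lies in $G_U$. For objects supported on $G_U$, this covers every associator that appears in the half-braiding axiom, the tensor product and the associativity constraint. So the subcategories of $\Z(\Vect_G^{\omega_U})$ and of $\B'$ supported on $G_U$ coincide. The resulting braided equivalence induces $\sigma$, and it preserves the canonical spherical structures.

(ii) The image of any $\varphi:\pi_1(M)\to G$ lies in $G_U$ for some $U$ of dimension at most $k$. By Lemma~\ref{local}, $\omega$ is a coboundary on $G_U$. So every summand in \eqref{DW} is $1$.
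\end{proof}

\begin{remark}
By (i), Theorems~\ref{main}(iii) and \ref{links}(i) fail for diagrams with a bounded number of components, already for crossed pointed categories and their equivariantizations. A surface bundle of genus $g$ has $\dim H_1(M,\F_p)\le2g+1$, and here $\kappa=\kappa'=1$. So by (ii), $\rho_g$ and $\rho_g'$ have the same character whenever $2g+1\le k$. Thus no finite list of links, of closed $3$-manifolds, or of mapping class group characters is a complete invariant of modular categories.
\end{remark}

\begin{thebibliography}{DGNO}

\bibitem[BB]{BB} M. B\"arenz and J. Barrett, \emph{Dichromatic state sum models for four-manifolds from pivotal functors}, Comm. Math. Phys. 360 (2018).

\bibitem[BDG]{BDG} P. Bonderson, C. Delaney, C. Galindo, E. Rowell, A. Tran and Z. Wang, \emph{On invariants of modular categories beyond modular data}, J. Pure Appl. Algebra 223 (2019).

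\bibitem[BEV]{BEV} K. Baker, J. Etnyre and J. Van Horn-Morris, \emph{Cabling, contact structures and mapping class monoids}, J. Differential Geom. 90 (2012).

\bibitem[BK]{BK} B. Bakalov and A. Kirillov Jr., \emph{Lectures on tensor categories and modular functors}, AMS, 2001.

\bibitem[DG]{DG} F. Deloup and C. Gille, \emph{Abelian quantum invariants indeed classify linking pairings}, J. Knot Theory Ramifications 10 (2001).

\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. 16 (2010).

\bibitem[DKS]{DKS} S. Datt, V. Kodiyalam and V. S. Sunder, \emph{Complete invariants for complex semisimple Hopf algebras}, Math. Res. Lett. 10 (2003).

\bibitem[DM]{DM} P. Deligne and J. Milne, \emph{Tannakian categories}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, AMS, 2015.

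\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[Gi]{Gi} P. Gilmer, \emph{Congruence and quantum invariants of $3$-manifolds}, Algebr. Geom. Topol. 7 (2007).

\bibitem[GRW]{GRW} A. Gainutdinov, I. Runkel and B. Wang, \emph{Crossed-module crossed braided categories}, arXiv:2609.07626.

\bibitem[GW]{GW} R. Goodman and N. Wallach, \emph{Symmetry, representations, and invariants}, Springer, 2009.

\bibitem[HT]{HT} T. Hagge and M. Titsworth, \emph{Geometric invariants for fusion categories}, arXiv:1509.03275.

\bibitem[KK]{KK} A. Kawauchi and S. Kojima, \emph{Algebraic classification of linking pairings on $3$-manifolds}, Math. Ann. 253 (1980).

\bibitem[La]{La} M. Lackenby, \emph{Fox's congruence classes and the quantum-$SU(2)$ invariants of links in $3$-manifolds}, Comment. Math. Helv. 71 (1996).

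\bibitem[Lo]{Lo} L. Lov\'asz, \emph{The rank of connection matrices and the dimension of graph algebras}, European J. Combin. 27 (2006).

\bibitem[LT]{LT} R. Luo and J. Tian, \emph{Inequivalent modular tensor categories with identical $S$, $T$ and $W$}, arXiv:2609.33231.

\bibitem[Me]{Me} E. Meir, \emph{Semisimple Hopf algebras via geometric invariant theory}, Adv. Math. 311 (2017).

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem[MR]{MR} G. Masbaum and J. Roberts, \emph{On central extensions of mapping class groups}, Math. Ann. 302 (1995).

\bibitem[MS]{MS} M. Mignard and P. Schauenburg, \emph{Modular categories are not determined by their modular data}, Lett. Math. Phys. 111 (2021).

\bibitem[My]{My} R. Myers, \emph{Open book decompositions of $3$-manifolds}, Proc. Amer. Math. Soc. 72 (1978).

\bibitem[N]{N} D. Naidu, \emph{Crossed pointed categories and their equivariantizations}, Pacific J. Math. 247 (2010); arXiv:1111.5246.

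\bibitem[NNW]{NNW} D. Naidu, D. Nikshych and S. Witherspoon, \emph{Fusion subcategories of representation categories of twisted quantum doubles of finite groups}, arXiv:0810.0032.

\bibitem[Tu1]{Tu1} V. Turaev, \emph{Quantum invariants of knots and $3$-manifolds}, de Gruyter, 1994.

\bibitem[Tu2]{Tu2} V. Turaev, \emph{Homotopy field theory in dimension $3$ and crossed group-categories}, arXiv:math/0005291.

\bibitem[TV]{TV} V. Turaev and A. Virelizier, \emph{Monoidal categories and topological field theory}, Birkh\"auser, 2017.

\bibitem[W]{W} X.-G. Wen, \emph{Topological orders in rigid states}, Int. J. Mod. Phys. B 4 (1990).

\bibitem[WW]{WW} X. Wen and X.-G. Wen, \emph{Distinguish modular categories and 2+1D topological orders beyond modular data: mapping class group of higher genus manifold}, arXiv:1908.10381.

\end{thebibliography}

\end{document}
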